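\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\kk}{\Bbbk}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
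\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}
\title[Associated varieties for restrictions]{Associated varieties for restrictions of Harish-Chandra modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E46. Secondary 17B35, 17B50}

\begin{abstract}
We consider the restriction of an irreducible Harish-Chandra module $X$ for a reductive Lie algebra $\fg$ to an algebraic subalgebra $\fh$, both over $\CC$ and after reduction modulo a prime $p$. We show that the associated variety of any nonzero finitely generated $\fh$-submodule of $X$ is the closure of the image in $\fh^*$ of the associated variety of $X$. For a discretely decomposable restriction to a reductive subalgebra, this image is shown to be closed. This proves Kobayashi's conjecture on associated varieties. It also shows that his necessary condition for discrete decomposability is sufficient.
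\end{abstract}
\maketitle

\section*{Introduction}

\subsection{} The associated variety $\cV_\fg(X)$ of a finitely generated module $X$ over a complex Lie algebra $\fg$ is a closed cone in $\fg^*$. For the Harish-Chandra module of a representation of a real reductive group, it is a finite union of nilpotent orbits (see \cite{Vo}). Kobayashi \cite{K1} brought this invariant into the study of branching laws. Let $\fg'\subseteq\fg$ come from a reductive subgroup, and let $\pr:\fg^*\to(\fg')^*$ be the restriction map. He proved that if an irreducible Harish-Chandra module $Y$ for $\fg'$ occurs in an irreducible Harish-Chandra module $X$ for $\fg$, then
\begin{equation}\label{incl}
\pr(\cV_\fg(X))\subseteq\cV_{\fg'}(Y).
\end{equation}
It follows that $X$ can decompose discretely over $\fg'$ only if $\pr(\cV_\fg(X))$ consists of nilpotent elements. He also proved the converse for the modules $A_{\mathfrak q}(\lambda)$ and symmetric pairs. This necessary condition underlies the classification in \cite{KO}.

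In \cite[Conjecture 5.11]{K2}, Kobayashi conjectured that \eqref{incl} is always an equality. The evidence collected there includes the oscillator representation with compact dual pairs, and the minimal representation of $O(p,q)$ with symmetric pairs. Oshima \cite{O} proved the conjecture for $A_{\mathfrak q}(\lambda)$ and symmetric pairs, and He \cite{He} treated the pair $(E_{6(-14)},\mathrm{Spin}(8,1))$. Related results for the varieties of annihilators are due to Kitagawa \cite{Ki}. To our knowledge, the conjecture has remained open in general.

\subsection{} A problem of similar shape arises for finite $W$-algebras. There a leading-term argument bounds the associated graded algebra from one side, and the difficulty is the opposite bound. Premet \cite{P1} obtained that bound by passing through an admissible ring to characteristic $p$, where the enveloping algebra is finite over its $p$-centre. Zeng and Shu \cite{ZS} developed this method to prove the PBW theorem for finite $W$-superalgebras.

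The support of a module over the $p$-centre has also been studied for $\mathcal D$-modules, notably by Kontsevich \cite{Ko} and Bitoun \cite{B}. The principle that nilpotent $p$-curvature is a form of regularity goes back to Katz \cite{Ka}.

\subsection{} The aim of this paper is to prove Kobayashi's conjecture by the reduction method of \cite{P1,ZS}. Let $G$ be a connected complex reductive group with Lie algebra $\fg$ and an involution $\theta$. Let $K$ be a connected finite cover of the identity component of $G^\theta$. Our first result needs neither reductivity of the subalgebra nor discreteness of the restriction.

\begin{theorem}\label{main1}
Let $X$ be an irreducible $(\fg,K)$-module, let $\fh$ be the Lie algebra of a closed algebraic subgroup $H\subseteq G$, and let $\pr:\fg^*\to\fh^*$ be the restriction map. Then every nonzero finitely generated $U(\fh)$-submodule $Y\subseteq X$ satisfies
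$$\cV_\fh(Y)=\overline{\pr(\cV_\fg(X))}.$$
\end{theorem}

Let $\sigma$ be the conjugation of $G$ with respect to a compact real form, chosen to commute with $\theta$. Thus $\theta$ is a Cartan involution of the real form fixed by $\sigma\theta$. We call $X$ \emph{discretely decomposable} over $\fg'$ if it is a union of $\fg'$-submodules of finite length.

\begin{theorem}\label{main2}
Let $X$ be an irreducible $(\fg,K)$-module, and let $\fg'$ be the Lie algebra of a connected algebraic subgroup $G'\subseteq G$ stable under $\theta$ and $\sigma$. The following statements hold.
\begin{itemize}
\item[(1)] If $Y\subseteq X$ is a nonzero $\fg'$-submodule of finite length, then
$$\pr(\cV_\fg(X))=\cV_{\fg'}(Y).$$
\item[(2)] The module $X$ is discretely decomposable over $\fg'$ if and only if $\pr(\cV_\fg(X))$ lies in the nilpotent cone of $\fg'$.
\end{itemize}
\end{theorem}

Statement (1) is Kobayashi's conjecture. It also holds when the centre of $\fg'$ is not algebraic (Remark \ref{centre}). The new implication in (2) is the ``if'' part.

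We now describe the proof. A good filtration of $X$ need not induce a good filtration of $Y$. So an element $f\in S(\fh)$ which kills $\gr X$ has no evident reason to be nilpotent on $\gr Y$, and for Whittaker modules it need not be (Remark \ref{whit}). In characteristic $p$, however, $f^p$ is the symbol of a central element $\zeta(f)$, and nilpotence of $\zeta(f)$ passes to submodules.

Two facts make this observation usable. The first is that $Y$ remains a submodule of $X$ modulo $p$. This is an enveloping-algebra analogue of a lemma of Hochster and Roberts \cite[Lemma 8.1]{HR}. The second is that, for a suitable reduction, the support of $X$ over the $p$-centre is a cone. Together they give Theorem \ref{main1}. To remove the closure in Theorem \ref{main2}, we estimate the shortest vectors in the fibres of $\pr$, in the spirit of Kempf and Ness \cite{KN}.

\subsection{} In \S\ref{prel} we recall the facts we need on nilpotent cones and associated varieties. In \S\ref{red} we introduce admissible rings and reduce the pair $Y\subseteq X$ modulo $p$. The modular form of Theorem \ref{main1} is proved in \S\ref{modp}. In \S\ref{overC} we return to $\CC$ and prove both theorems.

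\subsection{} We write $\kk$ for the algebraic closure of $\Fp$. For a Lie algebra $\fl$, the standard filtration of its enveloping algebra is $U_n(\fl)$, and $\gr U(\fl)=S(\fl)$ is regarded as the algebra of polynomial functions on $\fl^*$. A subscript $A$, $\Fp$ or $\kk$ denotes a model over that ring. A \emph{cone} is a subset stable under multiplication by nonzero scalars.

\section{Harish-Chandra modules and their associated varieties}\label{prel}

This section fixes notation and recalls the known inclusion.

\subsection{Symmetric pairs and nilpotent cones}\label{pairs}
Write $\fg=\fk\oplus\fs$ for the decomposition into the $(+1)$- and $(-1)$-eigenspaces of $\theta$, so that $\fk=\Lie K$. Put $x^*=-\sigma(x)$ for $x\in\fg$. Fix a symmetric bilinear form $B$ on $\fg$, invariant under $G$ and $\theta$, such that
$$\langle x,y\rangle:=B(x,y^*)$$
is a positive definite Hermitian form. Its norm is denoted by $|\cdot|$. We identify $\fg^*$ with $\fg$ by $B$, so that $\fk^\perp=\fs$.

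Let $P_1,\dots,P_\ell$ be homogeneous generators of $S(\fg)^G$ of positive degree. Their common zero set is the nilpotent cone $\cN_\fg$.

\begin{lemma}[Kostant--Rallis \cite{KR}]\label{KR}
The group $K$ has finitely many orbits on $\cN_\fg\cap\fs$. Every nonzero $e\in\cN_\fg\cap\fs$ belongs to an $\mathfrak{sl}_2$-triple whose semisimple element lies in $\fk$. In particular, each of these orbits is a cone.
\end{lemma}

\subsection{Associated varieties}
Let $M$ be a $U(\fl)$-module generated by a finite-dimensional subspace $M_0$. Filter it by $F_nM=U_n(\fl)M_0$. The \emph{associated variety} $\cV_\fl(M)\subseteq\fl^*$ is the support of the $S(\fl)$-module $\gr M$. It is a closed cone, independent of $M_0$.

A $(\fg,K)$-module is a $\fg$-module with a compatible algebraic action of $K$ whose differential is the action of $\fk$. Since $K$ is connected, an irreducible $(\fg,K)$-module $X$ is irreducible over $\fg$. It has an infinitesimal character, and $\cV_\fg(X)$ is a $K$-stable subset of $\cN_\fg\cap\fs$.

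\begin{lemma}[Kobayashi \cite{K1}]\label{easy}
Let $X$ be an irreducible $\fg$-module, $\fh\subseteq\fg$ a subalgebra, and $Y\subseteq X$ a nonzero finitely generated $U(\fh)$-submodule. Then $\pr(\cV_\fg(X))\subseteq\cV_\fh(Y)$.
\end{lemma}

\begin{proof}
Use the same generating subspace for $Y$ and for $X$. The image of the $S(\fh)$-linear map $\gr Y\to\gr X$ then generates $\gr X$ over $S(\fg)$. Hence every element of $S(\fh)$ which kills $\gr Y$ also kills $\gr X$.
\end{proof}

\section{Admissible rings and reduction modulo $p$}\label{red}

In this section we construct a reduction of the pair $Y\subseteq X$ which preserves both the inclusion and the two associated graded modules.

\subsection{Generic freeness relative to a subalgebra}
Let $A$ be a Noetherian domain and $\fl$ a Lie algebra over $A$ which is free of finite rank. Let $M$ be a finitely generated $U(\fl)$-module, filtered by a finite set of generators. By generic freeness \cite[Theorem 14.4]{E}, all components of $\gr M$ become free after inverting one nonzero element of $A$. Then $M$ is free as well. We need the following relative version.

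\begin{prop}\label{free}
Let $\fa\subseteq\fl$ be a subalgebra such that $\fa$ and $\fl/\fa$ are free over $A$. Let $M$ be a $U(\fl)$-module generated by a finitely generated $U(\fa)$-submodule $N$. Then $M/N$ becomes flat after inverting one nonzero element of $A$.
\end{prop}

\begin{proof}
Put $M_n=U_n(\fl)N$ for $n\geq0$ and $M_{-1}=0$. Induction on $n$ shows that $\fa M_n\subseteq M_n$. Hence $\fa$ acts on
$$\overline M:=\bigoplus_{n\geq0}M_n/M_{n-1}.$$
Each $x\in\fl$ induces an operator $\bar x$ of degree one on $\overline M$, which depends only on $x+\fa$. These operators commute with each other, because $[x,y]M_n\subseteq M_{n+1}$. Moreover $[a,\bar x]=\overline{[a,x]}$ for $a\in\fa$.

Thus $\overline M$ is a module over the Lie algebra $\fa\ltimes(\fl/\fa)$, in which $\fl/\fa$ is an abelian ideal. It is generated by the finitely many generators of $M_0=N$. So it becomes free after inverting one nonzero element of $A$. Each $M_n/M_{n-1}$ is then projective, and $M/N$ is an increasing union of iterated extensions of these modules. Hence it is flat.
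\end{proof}

\subsection{Admissible rings}
Fix $X$, $H$ and $Y$ as in Theorem \ref{main1}, and make the following choices.
\begin{itemize}
\item Generators $y_1,\dots,y_s$ of $Y$ over $U(\fh)$.
\item Representatives $\xi_1,\dots,\xi_r$ of the $K$-orbits on $\cN_\fg\cap\fk^\perp$.
\item A $K$-equivariant presentation of $\fg$-modules
\begin{equation}\label{pres}
U(\fg)\otimes E_1\longrightarrow U(\fg)\otimes E_0\longrightarrow X\longrightarrow0,
\end{equation}
where $E_0,E_1$ are finite-dimensional $K$-modules.
\item A split $\ZZ$-form of $G$, with a split maximal torus $T$ and a Borel subalgebra $\ft\oplus\fn$.
\end{itemize}
Let $z_i\in U(\fg)^G$ be the symmetrization of $P_i$. Let $\gamma:U(\fg)^T\to S(\ft)$ be the algebra homomorphism determined by $z-\gamma(z)\in U(\fg)\fn$. Choose $\lambda\in\ft^*$ such that each $z_i$ acts on $X$ by the scalar $\gamma(z_i)(\lambda)$.

\begin{defn}\label{adm}
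A finitely generated subring $A\subseteq\CC$ is called \emph{admissible} if it satisfies the conditions below, in which $L$ denotes an arbitrary algebraically closed field over $A$.
\begin{itemize}
\item[(A1)] The homomorphisms $K\to G\leftarrow H$ have models over $A$, with $K_A$ and $H_A$ smooth. The Lie algebras $\fk_A$ and $\fh_A$ are free submodules of $\fg_A$ with free quotients.
\item[(A2)] The $P_i$ and $z_i$ are $G_A$-invariant elements of $S(\fg_A)$ and $U(\fg_A)$, and $\lambda\in\ft_A^*$. The $z_i$ generate $U(\fg_L)^{G_L}$.
\item[(A3)] The $\xi_j$ lie in $\fg_A^*$. Every common zero of $\fk_L$ and $P_1,\dots,P_\ell$ in $\fg_L^*$ is $K(L)$-conjugate to the image of some $\xi_j$.
\item[(A4)] The first map of \eqref{pres} has a $K_A$-equivariant model over $A$, with cokernel $X_A$. The $y_j$ come from elements of $X_A$ which generate it over $U(\fg_A)$.
\item[(A5)] Put $Y_A=\sum_jU(\fh_A)y_j$, and filter $X_A$ and $Y_A$ using the generators $y_j$. Then $\gr X_A$, $\gr Y_A$ and $X_A/Y_A$ are flat over $A$.
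\end{itemize}
\end{defn}

\begin{lemma}\label{exist}
Every finite subset of $\CC$ is contained in an admissible ring.
\end{lemma}

\begin{proof}
Conditions (A1), (A4) and the first sentences of (A2) and (A3) are obtained by adjoining finitely many complex numbers and localizing.

Next invert $|W|$, where $W$ is the Weyl group, and localize so that the restrictions of the $P_i$ generate $S(\ft_A)^W$. They then generate $S(\ft_L)^W$. Outside finitely many characteristics, which we exclude, the restriction map $S(\fg_L)^{G_L}\to S(\ft_L)^W$ is injective (see \cite[\S9]{J}). So the $P_i$ generate $S(\fg_L)^{G_L}$, and induction on the degree gives the rest of (A2).

For (A3), consider the closed subscheme of $\fg_A^*$ defined by $\fk_A$ and the $P_i$. By Chevalley's theorem, the complement in it of the images of the orbit maps $k\mapsto k\xi_j$ is constructible. This complement has no point over the generic point of $\operatorname{Spec}A$, so it disappears after a localization.

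Finally, (A5) follows from generic freeness and Proposition \ref{free}. Localization preserves all the preceding conditions.
\end{proof}

We shall need a specialization to the prime field itself. The next fact is well known (compare \cite[\S4]{P2} and \cite{T}).

\begin{lemma}\label{Fp}
Every finitely generated subring $A\subseteq\CC$ admits a ring homomorphism $A\to\Fp$ for some prime $p$.
\end{lemma}

\begin{proof}
By the Nullstellensatz, $A$ maps to a number field. The image lies in a ring $\ZZ[1/m][t]/(\varphi)$, where $\varphi\in\ZZ[t]$ is monic and nonconstant. Infinitely many primes divide some value of $\varphi$ on $\ZZ$. Any such prime not dividing $m$ will do.
\end{proof}

\subsection{The modules over $\kk$}\label{overk}
Let $A$ be admissible. Since $\CC$ is flat over $A$, extension of scalars takes $X_A$, $Y_A$, $\gr X_A$ and $\gr Y_A$ to $X$, $Y$, $\gr X$ and $\gr Y$. By (A5) these four $A$-modules are torsion-free, so each embeds in its complexification. In particular, $z_i$ acts on $X_A$ by $\gamma(z_i)(\lambda)$, and the differential of the action of $K_A$ on $X_A$ is the action of $\fk_A$.

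Fix a homomorphism $A\to\Fp\subseteq\kk$, and put $X_\kk=X_A\otimes_A\kk$ and $Y_\kk=Y_A\otimes_A\kk$. Condition (A5) has the following immediate consequence.

\begin{corollary}\label{inj}
The map $Y_\kk\to X_\kk$ is injective. Moreover,
$$\gr X_\kk=(\gr X_A)\otimes_A\kk,\qquad\gr Y_\kk=(\gr Y_A)\otimes_A\kk.$$
\end{corollary}

\section{The $p$-support of Harish-Chandra modules over $\kk$}\label{modp}

In this section we prove the modular form of Theorem \ref{main1}. The setting is that of \S\ref{overk}.

\subsection{Notation and conventions}
The Lie algebra $\fg_{\Fp}$ is restricted, and by (A1) both $\fk_{\Fp}$ and $\fh_{\Fp}$ are restricted subalgebras. The map $x\mapsto x^p-x^{[p]}$ on $\fg_{\Fp}$ is $\Fp$-linear and takes central values. It therefore extends to a homomorphism of $\kk$-algebras
$$\zeta:S(\fg_\kk)\longrightarrow Z(U(\fg_\kk)).$$
Let $\Fr$ denote the Frobenius endomorphism of a group defined over $\Fp$. The following properties are checked on generators.
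\begin{itemize}
\item[(Z1)] $\zeta(S(\fh_\kk))\subseteq U(\fh_\kk)$.
\item[(Z2)] If $f\in S(\fg_{\Fp})$ is homogeneous of degree $d$, then $\zeta(f)\in U_{pd}(\fg_\kk)$ and its symbol is $f^p$.
\item[(Z3)] $\Ad(g)\zeta(f)=\zeta(\Ad(\Fr g)f)$ for $g\in G(\kk)$ and $f\in S(\fg_\kk)$.
\end{itemize}

\begin{defn}
The \emph{$p$-support} of $X_\kk$ is the zero set $\Sigma\subseteq\fg_\kk^*$ of the ideal $\zeta^{-1}(\Ann X_\kk)$.
\end{defn}

\subsection{The shape of the $p$-support}

\begin{prop}\label{cone}
The $p$-support $\Sigma$ is a cone.
\end{prop}

\begin{proof}
We proceed in three steps.

Step 1: $\Sigma$ is $K(\kk)$-stable and lies in $\fk_\kk^\perp$. The ideal $\Ann X_\kk$ is $K(\kk)$-stable, and $\Fr$ is surjective on $K(\kk)$. So the first claim follows from (Z3). The action of $\fk_\kk$ on $X_\kk$ is the differential of an algebraic action of $K_\kk$. Hence $x^p$ acts as $x^{[p]}$ for $x\in\fk_\kk$, which gives the second claim.

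Step 2: every $P_i$ vanishes on $\Sigma$. Let $\bar\lambda\in\ft_{\Fp}^*$ be the reduction of $\lambda$. By (A2), each $z\in U(\fg_\kk)^{G_\kk}$ acts on $X_\kk$ by $\gamma(z)(\bar\lambda)$. By (Z3), this applies to $z=\zeta(P_i)$.

As $P_i$ has weight zero, we have $P_i\in Q_i+S(\fg_{\Fp})\fn_{\Fp}$, where $Q_i\in S(\ft_{\Fp})$ has no constant term. For a root vector $e_\alpha\in\fn_{\Fp}$ we have $\zeta(e_\alpha)=e_\alpha^p$. Therefore $\gamma(\zeta(P_i))=\zeta(Q_i)$. For $t\in\ft_{\Fp}$ we have $\zeta(t)=t^p-t$, and this vanishes at $\bar\lambda$ because $\bar\lambda(t)\in\Fp$. Thus $\zeta(P_i)$ kills $X_\kk$.

Step 3: conclusion. By Steps 1 and 2, $\Sigma$ is a union of $K(\kk)$-orbits in the common zero set of $\fk_\kk$ and the $P_i$. That zero set is a cone, and by (A3) it consists of finitely many orbits. The group $\kk^\times$ permutes these orbits. Being divisible, it has no nontrivial finite quotient, so it preserves each of them.
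\end{proof}

\subsection{From leading terms to central elements}

\begin{lemma}\label{lead}
Let $f\in S(\fg_{\Fp})$ be homogeneous of degree $d>0$, and suppose that $f$ kills $\gr X_\kk$. Then $\zeta(f)$ acts nilpotently on $X_\kk$.
\end{lemma}

\begin{proof}
The module $\gr X_\kk$ is finitely generated over the subalgebra of $S(\fg_\kk)$ generated by the $p$-th powers of the elements of $\fg_{\Fp}$. Choose $v_j\in F_{n_j}X_\kk$, for $1\leq j\leq m$, whose classes generate it over this subalgebra. By (Z2) and induction on $n$, every element of $F_nX_\kk$ can be written as $\sum_j\zeta(a_j)v_j$ with $a_j\in S(\fg_\kk)$ and $p\deg a_j+n_j\leq n$.

The symbol $f^p$ of $\zeta(f)$ kills $\gr X_\kk$. Hence
$$\zeta(f)v_i=\sum_j\zeta(a_{ij})v_j,\qquad p\deg a_{ij}\leq pd+n_i-n_j-1.$$
Put $D=\det(f\delta_{ij}-a_{ij})\in S(\fg_\kk)$. Then $\zeta(D)$ kills every $v_j$. It is central, so it kills $X_\kk$. In each term of the determinant the differences $n_i-n_j$ sum to zero. It follows that
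$$D=f^m+(\text{terms of degree less than }md).$$

Let $\xi\in\Sigma$. By Proposition \ref{cone}, $D(t\xi)=0$ for all $t\in\kk^\times$. The coefficient of $t^{md}$ gives $f(\xi)=0$. By the Nullstellensatz, some power of $f$ lies in $\zeta^{-1}(\Ann X_\kk)$.
\end{proof}

\begin{theorem}\label{modular}
Let $f\in S(\fh_{\Fp})$ be homogeneous of positive degree. If $f$ kills $\gr X_\kk$, then a power of $f$ kills $\gr Y_\kk$.
\end{theorem}

\begin{proof}
By Lemma \ref{lead}, $\zeta(f)^N$ kills $X_\kk$ for some $N$. This element lies in $U(\fh_\kk)$ by (Z1), and it kills $Y_\kk$ by Corollary \ref{inj}. Therefore its symbol, which is $f^{pN}$ by (Z2), kills $\gr Y_\kk$.
\end{proof}

\section{Associated varieties of restrictions over $\CC$}\label{overC}

We now carry Theorem \ref{modular} back to characteristic zero. We then show that the projection is closed in the situation of Theorem \ref{main2}.

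\subsection{Proof of Theorem \ref{main1}}
Put $Z=\overline{\pr(\cV_\fg(X))}$, a closed cone containing $0$. Lemma \ref{easy} gives $Z\subseteq\cV_\fh(Y)$. Suppose that there is a point $w\in\cV_\fh(Y)\setminus Z$. Choose a homogeneous $f\in S(\fh)$ of positive degree which vanishes on $Z$ and has $f(w)=1$. As a function on $\fg^*$, it vanishes on $\cV_\fg(X)$. After replacing $f$ by a power, we may assume that it kills $\gr X$.

By Lemma \ref{exist}, there is an admissible ring $A$ with $f\in S(\fh_A)$ and $w\in\fh_A^*$. By Lemma \ref{Fp}, there is a homomorphism $A\to\Fp$. Let $\bar f$ and $\bar w$ be the reductions of $f$ and $w$. Since $\gr X_A\subseteq\gr X$, the element $f$ kills $\gr X_A$, and so $\bar f$ kills $\gr X_\kk$. By Theorem \ref{modular}, $\bar f$ vanishes on the support of $\gr Y_\kk$.

On the other hand, view $A$ as an $S(\fh_A)$-module by evaluation at $w$, and consider the finitely generated $A$-module
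$$M=(\gr Y_A)\otimes_{S(\fh_A)}A.$$
We have $M\otimes_A\CC\neq0$, because $w\in\cV_\fh(Y)$. So $M$ is supported on all of $\operatorname{Spec}A$, and $M\otimes_A\kk\neq0$. By Corollary \ref{inj}, this says that $\bar w$ lies in the support of $\gr Y_\kk$. But $\bar f(\bar w)=1$, a contradiction. \qed

\medskip
Sufficient conditions for a Harish-Chandra module to be torsion-free over a subalgebra were studied by Gyoja and Yamashita \cite{GY}. Theorem \ref{main1} gives an exact criterion.

\begin{corollary}
For every nonzero $x\in X$, the Gelfand--Kirillov dimension of $U(\fh)x$ equals $\dim\overline{\pr(\cV_\fg(X))}$. If $\pr(\cV_\fg(X))$ is dense in $\fh^*$, then $X$ is torsion-free over $U(\fh)$. Otherwise $X$ is a torsion $U(\fh)$-module.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main1} to $U(\fh)x$. Its associated variety is all of $\fh^*$ exactly when $x$ has zero annihilator in $U(\fh)$.
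\end{proof}

\begin{rem}\label{whit}
Theorem \ref{main1} fails for general irreducible $\fg$-modules. Let $\fg=\mathfrak{sl}_2$ with standard basis $e,h,f$, and let $X$ be an irreducible Whittaker module generated by a vector $v$ with $ev=v$. Then $X$ is free of rank one over $\CC[h]$. However, both $e$ and $h^2+4ef$ vanish on $\cV_\fg(X)$, so its projection to $(\CC h)^*$ is $\{0\}$. Here the $p$-support lies in the plane $e=1$ and is not a cone.
\end{rem}

\subsection{Closedness of the projection}
Let $G'$ be as in Theorem \ref{main2}. Then $G'$ is reductive and $B$ is nondegenerate on $\fg'$. The map $\pr$ becomes the orthogonal projection $\fg\to\fg'$, and it commutes with $\theta$, with $x\mapsto x^*$ and with $G'$. Let $K'$ be the identity component of $(G')^\theta$. Its subgroup $K'_c$ of $\sigma$-fixed points is a maximal compact subgroup, and preserves the norm. Lemma \ref{KR} applies to the pair $(\fg',K')$.

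\begin{prop}\label{closed}
Let $V\subseteq\fs$ be a nonempty Zariski closed $K$-stable cone such that $\pr(V)\subseteq\cN_{\fg'}$. Then $\pr(V)$ is closed.
\end{prop}

\begin{proof}
Put $Z=\overline{\pr(V)}$. It is a finite union of $K'$-orbits in $\cN_{\fg'}\cap\fs$, so it is the union of the closures of those orbits which are open in $Z$. Let $\cO$ be such an orbit. It meets the dense $K'$-stable set $\pr(V)$, so $\cO\subseteq\pr(V)$. We must show that $\overline\cO\subseteq\pr(V)$, and we may assume $\cO\neq\{0\}$. For $e\in\cO$ put
$$\psi(e)=\min\{|\xi| : \xi\in V,\ \pr\xi=e\}.$$
Fix a constant $c$ with $|[x,y]|\leq c|x||y|$ for all $x,y\in\fg$. Our goal is a linear bound for $\psi$.

\smallskip
Step 1: \emph{$[\pr\xi,\xi]=0$ for every $\xi\in V$.} Put $e=\pr\xi$. The function $B(\pr\xi,\pr\xi)$ vanishes on $V$, because $\pr(V)$ is nilpotent. Differentiating along the $K$-orbit of $\xi$ gives
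$$0=B(e,[\kappa,\xi])=B(\kappa,[\xi,e])\qquad(\kappa\in\fk).$$
Since $[\xi,e]\in[\fs,\fs]\subseteq\fk$, it is zero.

\smallskip
Step 2: \emph{if $\xi\in V$ realizes the minimum $\psi(e)$, then $\mu:=\pr[\xi,\xi^*]$ satisfies}
\begin{equation}\label{est}
|\mu|\leq c\,|e|^{1/2}|\xi|^{3/2}.
\end{equation}
The set $K\xi\cap\pr^{-1}(\cO)$ is open in the orbit $K\xi$. It maps $K'$-equivariantly, hence submersively, onto $\cO$. The fibre through $\xi$ is a complex manifold with tangent space $[\fk,\xi]\cap\ker\pr$, and the norm on this fibre is minimal at $\xi$. So the functional $u\mapsto B(u,\xi^*)$ on $[\fk,\xi]$ factors through $\pr$. Thus there is $\eta\in\fg'\cap\fs$ such that $B([\kappa,\xi],\xi^*-\eta)=0$ for all $\kappa\in\fk$. As in Step 1, this gives
\begin{equation}\label{lagr}
[\xi,\xi^*]=[\xi,\eta].
\end{equation}
Applying $\pr$, we obtain $\mu=[e,\eta]$.

Consider the bilinear form
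$$\beta(a,b)=B([e,a],[\xi,b])=-B(a,(\ad e)(\ad\xi)b).$$
The operators $\ad e$ and $\ad\xi$ are skew for $B$, and they commute by Step 1. Hence $\beta$ is symmetric. It depends on $b$ only through $[\xi,b]$, so by symmetry it depends on $a$ only through $[\xi,a]$. By \eqref{lagr}, $\beta(\eta,\eta)=\beta(\xi^*,\xi^*)$. Since $\mu^*=\mu$ and $\mu\in\fg'$, we get
$$|\mu|^2=B(\mu,[\xi,\eta])=\beta(\eta,\eta)=B([e,\xi^*],[\xi,\xi^*])\leq c^2|e||\xi|^3.$$
This proves \eqref{est}.

\smallskip
Step 3: \emph{a contracting path.} Choose $e_0\in\cO$ and an $\mathfrak{sl}_2$-triple in $\fg'$ containing $e_0$, with semisimple element $h_0\in\Lie K'$. The element $h_0$ is the derivative of a cocharacter of $K'$. After conjugating by $K'$, we may therefore assume $h_0^*=h_0$. The eigenspaces $\fg(j)$ of $\ad h_0$ are then mutually orthogonal for $\langle\cdot,\cdot\rangle$.

Let $P'\subseteq K'$ be the parabolic subgroup defined by the nonnegative eigenvalues of $\ad h_0$. Then $K'=K'_cP'$. Both $\psi$ and the norm are $K'_c$-invariant, so it is enough to bound $\psi(e)$ for $e\in P'e_0$. Such an element has the form
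$$e\in e_1+\bigoplus_{j>2}\fg(j),\qquad e_1\in\cO\cap\fg(2).$$
For $t\geq0$ put $e(t)=\exp(-t\ad h_0)e\in\cO$. Then
\begin{equation}\label{decay}
|e(t)|\leq\exp(-2t)|e|,\qquad\lim_{t\to\infty}\exp(2t)e(t)=e_1.
\end{equation}
The function $\psi$ is locally bounded on $\cO$, because the orbit map $K'\to\cO$ has local continuous sections. It is homogeneous of degree one, because $V$ and $\cO$ are cones. Hence \eqref{decay} gives $\psi(e(t))\to0$ as $t\to\infty$.

\smallskip
Step 4: \emph{the linear bound.} Put $u(t)=\psi(e(t))^{1/2}>0$. The operators $\exp(\delta\ad h_0)$ preserve $V$, commute with $\pr$, and have norm at most $\exp(c|h_0||\delta|)$. So $\log u$ is Lipschitz, and $u$ is locally absolutely continuous.

Let $t>0$ be a point where $u$ is differentiable. Let $\xi\in V$ realize $\psi(e(t))$, so that $|\xi|=u(t)^2$. The function
$$\delta\longmapsto|\exp(-\delta\ad h_0)\xi|^2-u(t+\delta)^4$$
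is nonnegative and vanishes at $\delta=0$. Its derivative there is zero, which means that
$$4u(t)^3u'(t)=-2\langle[h_0,\xi],\xi\rangle=-2B(h_0,\mu),\qquad\mu=\pr[\xi,\xi^*].$$
By \eqref{est} and \eqref{decay},
$$|u'(t)|\leq\tfrac12c\,|h_0|\,|e(t)|^{1/2}\leq\tfrac12c\,|h_0|\exp(-t)\,|e|^{1/2}.$$
Integrating over $[0,\infty)$ and using $u(t)\to0$, we obtain
\begin{equation}\label{linear}
\psi(e)\leq\tfrac14c^2|h_0|^2\,|e|\qquad\text{for all }e\in\cO.
\end{equation}

Every point of $\overline\cO$ is the limit of a sequence in $\cO$. By \eqref{linear}, this sequence has a bounded sequence of preimages in the closed set $V$. A limit point of the preimages maps to the given point. Hence $\overline\cO\subseteq\pr(V)$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Put $V=\cV_\fg(X)$.

(1) Each composition factor of $Y$ has an infinitesimal character, so $\cV_{\fg'}(Y)\subseteq\cN_{\fg'}$. By Theorem \ref{main1}, $\overline{\pr(V)}=\cV_{\fg'}(Y)$. Proposition \ref{closed} now applies and shows that $\pr(V)$ is closed.

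(2) The condition is necessary by Lemma \ref{easy}. Conversely, suppose that $\pr(V)\subseteq\cN_{\fg'}$. Let $\widetilde K'$ be the identity component of the preimage of $K'$ in $K$. The module $X$ is the union of the submodules $Y=U(\fg')Y_0$, where $Y_0$ runs over the nonzero finite-dimensional $\widetilde K'$-stable subspaces. It suffices to show that each such $Y$ has finite length.

By Theorem \ref{main1}, $\cV_{\fg'}(Y)\subseteq\cN_{\fg'}\cap\fs$. By Lemma \ref{KR}, every $K'$-orbit in this set has $0$ in its closure. Put $R=S(\fg')/\Ann(\gr Y)$. The $K'$-invariants of its reduced quotient are therefore constant, and so the finitely generated algebra $R^{K'}$ is finite-dimensional. Each $\widetilde K'$-isotypic component of $\gr Y$ is a finitely generated $R^{K'}$-module, hence is finite-dimensional. Thus $Y$ is a finitely generated $(\fg',\widetilde K')$-module with finite multiplicities. By Harish-Chandra's theorem \cite[Theorem 4.2.1]{W}, it has finite length. \qed

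\begin{rem}\label{centre}
Theorem \ref{main2}(1) holds for any subalgebra $\fg'$ stable under $\theta$ and $\sigma$, algebraic or not. Write $\fg'=\mathfrak z\oplus\fh$, where $\mathfrak z$ is the centre and $\fh=[\fg',\fg']$ is semisimple, hence algebraic. Since $\mathfrak z$ acts by scalars on each composition factor of $Y$, the module $Y$ has finite length over $\fh$, and $\cV_{\fg'}(Y)=\{0\}\times\cV_\fh(Y)$. By Lemma \ref{easy}, the elements of $\cV_\fg(X)$ vanish on $\mathfrak z$. The assertion now follows from the theorem applied to $\fh$.
\end{rem}

\end{document}
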